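\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\numberwithin{equation}{section}

\title[Critical exponents for unique continuation]{Critical exponents for unique continuation in fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth elliptic operator $F$ in dimension $n\ge3$, we determine the critical H\"older exponent of $f$ for unique continuation between two solutions of $F(D^2u)=f$. It is always $0$, $1/2$ or $1$, and an algebraic condition on $D^2F$ decides which. The operators with exponent below $1$ are exactly the Laplace, real Monge--Amp\`ere and special Lagrangian operators, up to symplectic changes of variables. For all others, including the complex Monge--Amp\`ere and intermediate Hessian operators, continuation holds for Lipschitz $f$ and fails in every H\"older class.
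\end{abstract}
\maketitle

\section{Introduction}

Mooney asked whether two convex functions with the same Monge--Amp\`ere density, bounded above and below, must coincide once they agree on an open set \cite[\S6.1]{Mooney18}. He had proved that they do when the density is positive and $C^{1,\alpha}$ \cite{Mooney15}. Lu showed that the answer for bounded densities is yes in the plane and no in higher dimensions \cite{Lu}. We ask how much regularity is needed, and how the answer depends on the equation.

Let $\Gamma$ be a connected open set of symmetric $n\times n$ matrices. Let $F\in C^\infty(\Gamma)$ be elliptic, meaning that $a=DF(M)$ is positive definite for all $M\in\Gamma$. Consider $u,v\in C^2(\Omega)$ with Hessians in $\Gamma$ and
\begin{equation}\label{eq:pair}
 F(D^2u)=F(D^2v)=f\qquad\text{in a connected open set }\Omega\subset\R^n .
\end{equation}
We say that \emph{unique continuation holds} for a class of functions $f$ if, for every such pair, $u=v$ on a nonempty open set implies $u=v$ in $\Omega$.

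In the plane no condition on $f$ is needed \cite{BN}. In any dimension $f\in C^{1,\alpha}$ is enough, because $u-v$ then solves a linear equation with Lipschitz coefficients. Armstrong and Silvestre treated a single viscosity solution that vanishes on an open set \cite{AS}. For linear equations with $n\ge3$, Pli\'s, Miller and Mandache found counterexamples with H\"older coefficients \cite{Plis,Miller,Mandache}. Tarama and Jeznach proved continuation for log-Lipschitz coefficients \cite{Tarama,Jeznach}, and Jeznach showed that a scalar conductivity may even be $C^\alpha$ with $\alpha>2/3$. The linear counterexamples do not transfer to \eqref{eq:pair}, where the coefficients are determined by the solutions.

Write $\xi^2=\xi\otimes\xi$, $a(\xi,\eta)=\xi^Ta\eta$, and $\B[X,Y]=D^2F(M)[X,Y]$.

\begin{definition}
$F$ is \emph{flat} at $M$ if $\B[X,Y]=\mu\,(a:X)(a:Y)$ for some $\mu\in\R$. It is \emph{isotropic} at $M$ if $\B[\xi^2,\eta^2]$ has the same value for all pairs $\xi,\eta$ that are orthonormal with respect to $a$.
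\end{definition}

Flatness implies isotropy. These two conditions decide the problem.

\begin{theorem}\label{thm:main}
Let $n\ge3$.
\begin{enumerate}
\item If $F$ is flat throughout $\Gamma$, unique continuation holds for all continuous $f$.
\item If $F$ is isotropic throughout $\Gamma$ but not flat throughout $\Gamma$, it holds for $f\in C^\alpha$ when $\alpha>1/2$ and fails for every $\alpha<1/2$.
\item For every other $F$, it holds for Lipschitz $f$ and fails for $f\in C^\alpha$ for every $\alpha<1$.
\end{enumerate}
\end{theorem}

Isotropic operators can be listed. We call $F$ \emph{normalized} at $M_0$ if we have subtracted a quadratic polynomial, changed variables linearly and subtracted a constant, so that $M_0=0$, $F(0)=0$ and $DF(0)=I$.

\begin{theorem}\label{thm:class}
Let $n\ge3$ and let $F$ be normalized. Then $F$ is isotropic near $0$ if and only if, near $0$,
\begin{equation}\label{eq:normal}
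 \Phi(F(M))=\tr\Theta_\varkappa\bigl(M(I+PM)^{-1}\bigr),\qquad
 \Theta_\varkappa(s)=\int_0^s\frac{d\sigma}{1+\varkappa\sigma^2},
\end{equation}
for some smooth $\Phi$ with $\Phi'>0$, some symmetric matrix $P$ and some $\varkappa\in\R$.
\end{theorem}

The map $M\mapsto M(I+PM)^{-1}$ is the action on Hessians of the symplectic shear $(x,Du)\mapsto(x+PDu,Du)$. Thus $\varkappa=0$ gives the Laplacian and $\varkappa>0$ gives the special Lagrangian operator of Harvey and Lawson \cite{HL}. After one more shear, $\varkappa<0$ gives $\log\det$. Such operators arise in Warren's work on pseudo-Euclidean calibrations \cite{Warren}. Theorems~\ref{thm:main} and~\ref{thm:class} characterize this family by unique continuation below the Lipschitz class.

The counterexamples exist arbitrarily close to a quadratic polynomial.

\begin{theorem}\label{thm:counter}
Let $n\ge3$, $M_0\in\Gamma$ and $\varepsilon>0$. Assume either
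\begin{itemize}
\item[(A)] $F$ is not flat at $M_0$ and $0<\alpha<1/2$, or
\item[(B)] $F$ is not isotropic at $M_0$ and $0<\alpha<1$.
\end{itemize}
Then there are distinct $u,v\in C^{2,\alpha}(B_1)$ with $F(D^2u)=F(D^2v)$ such that $u=v=\frac12x^TM_0x$ on a half-ball and
\[
 \|D^2u-M_0\|_{C^\alpha(B_1)}+\|D^2v-M_0\|_{C^\alpha(B_1)}\le\varepsilon .
\]
\end{theorem}

\begin{corollary}\label{cor:examples}
For the complex Monge--Amp\`ere operator $\det(u_{j\bar k})$ on $\mathbb C^m$, $m\ge2$, and for $\sigma_k(D^2u)$ with $2\le k<n$, unique continuation holds for positive Lipschitz $f$ and fails in every H\"older class. For $n\ge3$, the Lagrangian phase operator $\tr\arctan D^2u$, the quotient $\sigma_n/\sigma_{n-1}$ and the real determinant have critical exponent $1/2$.
\end{corollary}

We do not decide the endpoint $\alpha=1/2$ in Theorem~\ref{thm:main}(2). Our operators are smooth, so the question of \cite{AS} on Pucci's equation is not addressed.

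The positive half of Theorem~\ref{thm:main}(2) rests on a cancellation. For isotropic $F$, the first-order variation of the linearized coefficients is a change of variables. The remainder has size $r^{2\alpha}$ at scale $r$, so the coefficients are Lipschitz in harmonic coordinates when $\alpha>1/2$. Harmonic coordinates are used here as in \cite{DK}, and a similar quadratic gain underlies the rigidity theorem of \cite{CDS}.

The counterexamples use Miller's waves, which alternate between two directions while their frequency grows. When isotropy fails, a slowly varying background can favor either direction, and the waves are exchanged at almost no cost. To get an exact pair we follow the scheme of \cite{Lu}: correct both the background and the difference, invert a frozen operator by shifting frequencies, patch, and apply a contraction. Lu's inverse uses the form of the determinant and controls Hessians in $L^\infty$. Ours works for every nonflat $F$ and in H\"older spaces.

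Section~\ref{sec:pre} collects preliminary facts. Section~\ref{sec:class} proves Theorem~\ref{thm:class}, and Section~\ref{sec:uc} proves the continuation results. Sections~\ref{sec:waves}--\ref{sec:exact} prove Theorem~\ref{thm:counter}, and Section~\ref{sec:end} completes the proofs.

\section{Preliminaries}\label{sec:pre}

Flatness and isotropy are preserved by normalization and by replacing $F$ with $\Phi\circ F$, where $\Phi'>0$. From now on $n\ge3$.

\subsection{Regularity}

\begin{lemma}\label{lem:reg}
Let $u\in C^2$ solve $F(D^2u)=f$. If $f\in C^\alpha$ with $0<\alpha<1$, then $u\in C^{2,\alpha}_{\rm loc}$. If $f$ is Lipschitz, then $D^2u$ locally has modulus of continuity $Cr\log(1/r)$.
\end{lemma}

\begin{proof}
Near a given point the Hessian is almost constant, so we may modify $F$ to make $DF$ uniformly close to a constant matrix. The Cordes--Nirenberg estimate, applied to difference quotients, gives $C^{2,\bar\alpha}$ estimates with $\bar\alpha>\alpha$ for constant right-hand sides. The first claim then follows from Caffarelli's perturbation theorem \cite[Theorem~8.1]{CC}.

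If $f$ is Lipschitz, difference quotients give $u_e\in W^{2,2n}_{\rm loc}$ and $DF(D^2u):D^2u_e=f_e$. The coefficients are $C^{1/2}$. Freezing them at $x_1$ gives a constant-coefficient equation whose right side has bounded $L^{2n}$ averages on all small balls $B_r(x_1)$. Split its Newtonian potential into dyadic annuli about $x_1$. For $r=|x-x_1|$, the ball $B_{2r}(x_1)$ and each larger annulus contribute at most $Cr$ to $Du_e(x)-Du_e(x_1)$.
\end{proof}

\subsection{The second differential}

We use repeatedly that a real polynomial vanishing on $\{\xi\cdot\eta=0\}$ is divisible by $\xi\cdot\eta$.

\begin{lemma}\label{lem:iso}
$F$ is isotropic at $M$ if and only if
\begin{equation}\label{eq:iso}
 \B[X,Y]=\mu\,(a:X)(a:Y)+\tr(aXbY)
\end{equation}
for some $\mu\in\R$ and some symmetric $b$, which are then unique. If $F$ is not isotropic at $M$, there is an $a$-orthonormal triple $\nu,\omega,\omega'$ with $\B[\nu^2,\omega^2]\ne\B[\nu^2,\omega'^2]$.
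\end{lemma}

\begin{proof}
Take $a=I$, and suppose that no such triple exists. For each unit $\nu$, the form $\omega\mapsto\B[\nu^2,\omega^2]$ on $\nu^\perp$ then equals $\mu(\nu)|\omega|^2$. By symmetry, $\mu(\nu)=\mu(\omega)$ when $\nu\perp\omega$. Since $n\ge3$, $\mu$ is constant. Hence
\[
 \B[\xi^2,\eta^2]-\mu|\xi|^2|\eta|^2=(\xi\cdot\eta)\,b(\xi,\eta)
\]
with $b$ bilinear and symmetric. This is \eqref{eq:iso}, since the matrices $\xi^2$ span. Conversely, \eqref{eq:iso} implies isotropy with common value $\mu$, and $\mu$ determines $b$.
\end{proof}

\begin{lemma}\label{lem:frame}
Let $F$ be normalized and not flat at $0$. There are orthonormal vectors $\nu,e,e'$ and nonparallel unit vectors $\omega_1,\omega_2\in\operatorname{span}(e,e')$ such that, with $\zeta_l=-\nu+i\omega_l$,
\begin{equation}\label{eq:H}
 \B[\zeta_l^2,\omega_l^2]\ne0,\qquad \B[\zeta_l^2,e^2+e'^2]\ne0\qquad(l=1,2).
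\end{equation}
If $F$ is not isotropic at $0$, we can also arrange that
\begin{equation}\label{eq:aniso}
 \B[\nu^2,\omega_1^2]\ne\B[\nu^2,\omega_2^2].
\end{equation}
\end{lemma}

\begin{proof}
Parametrize the choices by a rotation and two angles. Each requirement says that a real analytic function on the connected manifold $SO(n)\times\R^2$ is nonzero. It therefore suffices to satisfy them one at a time. Lemma~\ref{lem:iso} does this for \eqref{eq:aniso}.

For \eqref{eq:H}, suppose that, for some $\epsilon\in\{0,1\}$,
\begin{equation}\label{eq:bad}
 \B[\zeta^2,\omega^2+\epsilon\omega'^2]=0,\qquad\zeta=-\nu+i\omega,
\end{equation}
for all orthonormal triples $\nu,\omega,\omega'$. Replacing $(\nu,\omega)$ by $(\omega,-\nu)$ multiplies $\zeta$ by $i$. Subtracting the two identities and taking real parts gives $\B[\nu^2-\omega^2,\nu^2-\omega^2]=0$.

Write $\xi\odot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$. We have shown that $\B[\xi\odot\eta,\xi\odot\eta]$ vanishes when $\xi\perp\eta$. It therefore equals $(\xi\cdot\eta)Q(\xi,\eta)$ with $Q$ symmetric. The form
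\[
 \B'[X,Y]=\B[X,Y]-\tfrac12\bigl((\tr X)(Q:Y)+(\tr Y)(Q:X)\bigr)
\]
then satisfies $\B'[X,X]=0$ for $X=\xi^2$ and for $X=\xi^2-\eta^2$. So $\B'[\xi^2,\eta^2]=0$ for all $\xi,\eta$, and $\B'=0$. Since $\tr\zeta^2=0$, \eqref{eq:bad} now reads $Q(\zeta,\zeta)=0$. Thus $Q$ is a multiple of $I$ and $F$ is flat at $0$, a contradiction.
\end{proof}

\subsection{A Carleman estimate}

Let $G$ be a symmetric, uniformly elliptic, Lipschitz matrix field on the annulus $\mathcal A=\{r_1<|y|<r_2\}$, $r_1>0$. There is a smooth weight $\varphi(|y|)$, with $\varphi'<0$ on $[r_1,r_2]$, such that
\begin{equation}\label{eq:carleman}
 \sum_{j=0}^2\tau^{3/2-j}\|e^{\tau\varphi}D^jW\|_{L^2}\le C\|e^{\tau\varphi}G:D^2W\|_{L^2}
 \qquad(W\in C^2_c(\mathcal A),\ \tau\ge\tau_0).
\end{equation}
Here $\varphi,C,\tau_0$ depend only on $n,r_1,r_2$ and the ellipticity and Lipschitz constants. This is classical; see \cite[Theorem~8.3.1]{Hormander} and, for Lipschitz coefficients, \cite[\S13.5]{Vessella}.

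Let $\chi\in C_c^\infty(\mathcal A)$ and $W\in C^2(\mathcal A)$. Applying \eqref{eq:carleman} to $\chi W$ and absorbing terms gives $\varepsilon_0>0$, with the same dependence, such that
\begin{equation}\label{eq:hyp}
 |G:D^2W|\le\varepsilon_0\bigl(\tau^{-1/2}|D^2W|+\tau^{1/2}|DW|\bigr)\quad\text{on }\supp\chi
\end{equation}
implies
\begin{equation}\label{eq:cut}
 \|e^{\tau\varphi}\chi W\|_{L^2}\le C\|\chi\|_{C^2}\,\bigl\|e^{\tau\varphi}(|W|+|DW|)\bigr\|_{L^2(\supp D\chi)} .
\end{equation}

\section{Proof of Theorem~\ref{thm:class}}\label{sec:class}

Assume that $F$ is isotropic near $0$. By uniqueness, $\mu$ and $b$ in \eqref{eq:iso} are smooth functions of $M$. Set $g=a^{-1}$ and $Z=-\frac12bg$. Then \eqref{eq:iso} says
\begin{equation}\label{eq:dg}
 \partial_Xa=\mu\,(a:X)\,a+\tfrac12(aXb+bXa),\qquad
 \partial_Xg=-\mu\,(a:X)\,g+XZ+Z^TX .
\end{equation}

\textbf{Step 1: Remove $\mu$.} If $X\xi=0$, then $\partial_X\log g(\xi,\xi)=-\mu\,dF(X)$. Any two rank-one matrices $X,Y$ have a common null vector $\xi\ne0$, because $n\ge3$. So the one-form $\mu\,dF$ is exact on every plane parallel to $X$ and $Y$. Rank-one matrices span, so $d\mu\wedge dF=0$, and locally $\mu$ is a function of $F$. Replace $F$ by $\Phi\circ F$, where $\Phi''+\mu\Phi'=0$, $\Phi(0)=0$ and $\Phi'(0)=1$. Then $\mu=0$.

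\textbf{Step 2: Show that $g$ is quadratic.} We now have
\[
 \partial_{\eta^2}\,g(\xi,\xi)=2(\eta\cdot\xi)(\eta^TZ\xi).
\]
Hence any higher derivative of $g(\xi,\xi)$ that involves $\partial_{\eta^2}$ is divisible by $\eta\cdot\xi$. A quadratic form in $\xi$ with three pairwise nonproportional linear factors is zero. So all third derivatives of $g$ vanish. In the same way,
\[
 \partial_{\eta^2}\partial_{\eta'^2}\,g(\xi,\xi)=2(\eta\cdot\xi)(\eta'\cdot\xi)\,Q(\eta,\eta')
\]
with $Q$ a constant symmetric matrix. With the symmetric matrix $P=Z(0)=-\frac12b(0)$, this gives
\[
 g=I+MP+PM+MQM,\qquad Z=P+QM .
\]

\textbf{Step 3: Integrate.} The matrix $gZ=-\frac12gbg$ is symmetric. Its linear part in $M$ is $QM+MP^2+PMP$. So $Q-P^2$ commutes with every symmetric $M$, and $Q=P^2+\varkappa I$. Put $S=I+PM$ and $N=MS^{-1}$. Then $N$ is symmetric and
\[
 g=S^T(I+\varkappa N^2)S,\qquad dN=S^{-T}\,dM\,S^{-1}.
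\]
Therefore $dF=\tr(g^{-1}dM)=\tr((I+\varkappa N^2)^{-1}dN)$, which is \eqref{eq:normal}.

Conversely, the right side of \eqref{eq:normal} has $a^{-1}=I+MP+PM+MQM$ with $Q=P^2+\varkappa I$. Differentiating gives
\[
 \B[\xi^2,\eta^2]=-2\,a(\xi,\eta)\,\xi^T(P+QM)a\eta,
\]
which vanishes when $a(\xi,\eta)=0$. \qed

\section{Unique continuation}\label{sec:uc}

Let $w=u-v$, and let $E\neq\emptyset$ be the interior of $\{w=0\}$. Suppose that $x_0\in\partial E\cap\Omega$. Then $D^2u(x_0)=D^2v(x_0)$, so near $x_0$ both Hessians lie in a small ball in $\Gamma$. To reach a contradiction it suffices to find $C^1$ coordinates $y$ near $x_0$ with the following property:
\begin{equation}\label{eq:double}
 w=0\text{ on }B_r(y_1)\quad\Longrightarrow\quad w=0\text{ on }B_{2r}(y_1),
\end{equation}
whenever $B_{4r}(y_1)$ lies in the chart. Indeed, we may apply \eqref{eq:double} to the largest ball in $E$ centered at a point of $E$ close to $x_0$.

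\subsection{Isotropic operators}\label{sec:half}

Let $F$ be isotropic and $f\in C^\alpha$ with $1/2<\alpha<1$. Then $u,v\in C^{2,\alpha}$. By Step~1 of Section~\ref{sec:class} we may assume $\mu=0$. Set $a(x)=DF(D^2v(x))$. Taylor's formula gives
\begin{equation}\label{eq:quad}
 |a:D^2w|\le C|D^2w|^2 .
\end{equation}
Let $y$ be harmonic coordinates near $x_0$ for the $C^\alpha$ metric $a^{-1}$. They are obtained by solving the Laplace--Beltrami equation in a small ball with boundary values $x$. By Schauder estimates, $y$ is a $C^{1,\alpha}$ diffeomorphism with $Dy$ close to $I$.

\begin{lemma}\label{lem:harmonic}
The matrix $G=Dy\,a\,Dy^T$ is Lipschitz near $x_0$.
\end{lemma}

\begin{proof}
Fix $x_1$ near $x_0$, and let $M_1,a_1,b_1$ be the values of $D^2v,a,b$ there. Put $X=D^2v-M_1$ and
\[
 z(x)=x-x_1-\tfrac12b_1\bigl(Dv(x)-Dv(x_1)-M_1(x-x_1)\bigr).
\]
This is a $C^{1,\alpha}$ chart, with size and bounds independent of $x_1$. In it the inverse metric is
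\[
 \tilde a=(I-\tfrac12b_1X)\,DF(M_1+X)\,(I-\tfrac12Xb_1).
\]
By \eqref{eq:dg}, the terms linear in $X$ cancel. So $\tilde a-a_1$ is a smooth function of $X$ that vanishes to second order at $X=0$. The weak Laplace--Beltrami equation for a component of $y$ therefore takes the form
\[
 \diver_z(a_1D_zy)=\diver_zV,\qquad |V|\le Cr^{2\alpha},\quad [V]_{C^\alpha}\le Cr^\alpha\quad\text{on }\{|z|<r\}.
\]
Up to a smooth term with uniform bounds, $D_zy$ is a Calder\'on--Zygmund transform of a cutoff of $V$. Let $|z|=r$, and split $V$ smoothly at radius $4r$. The transform of the inner part is bounded by $Cr^{2\alpha}$. On $B_r$, the transform of the outer part has gradient at most
\[
 C\int_{2r<|z'|<1}|z'|^{2\alpha-n-1}\,dz'\le C,
\]
because $2\alpha>1$. Thus $|D_zy(z)-D_zy(0)|\le C|z|$. Since $G=D_zy\,\tilde a\,D_zy^T$, we obtain $|G(x)-G(x_1)|\le C|x-x_1|$.
\end{proof}

We now prove \eqref{eq:double}, taking $y_1=0$ and regarding $G$ as a function of $y$. Fix
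\[
 \tfrac12<\beta<\alpha,\qquad \beta/\alpha<\gamma<1,\qquad\delta=\tau^{-\gamma}.
\]
Let $y^\tau$ be the mollification of $y$ at scale $1/\tau$. Then
\[
 |y^\tau-y|+|Dy^\tau-Dy|\le C\tau^{-\alpha},\qquad|D^2y^\tau|\le C\tau^{1-\alpha}.
\]
For large $\tau$, $y^\tau$ is a diffeomorphism, and we write $w=W\circ y^\tau$. At every point where $|D^2w|\le\tau^{-\beta}$, the chain rule, \eqref{eq:quad} and Lemma~\ref{lem:harmonic} give
\[
 |G:D^2W|\le C\tau^{-\beta}|D^2W|+C\tau^{1-\alpha}|DW| .
\]
This implies \eqref{eq:hyp} for large $\tau$.

Let $U_t=\{|y^\tau|<t\}$ and
\[
 t^*=\sup\{t\le2r:\ |D^2w|\le\tau^{-\beta}\text{ on }U_t\}.
\]
Since $w=0$ on $U_{3r/4}$, we have $t^*\ge3r/4$. Apply \eqref{eq:cut} on the annulus $r/2<|y|<3r$. Use a cutoff supported in $|y|<t^*$ and equal to $1$ for $2r/3\le|y|\le t^*-\delta$. The inner transition contributes nothing, and $W,DW$ are bounded uniformly in $\tau$. Hence
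\[
 \|w\|_{L^2(U_{t^*-2\delta})}\le C\delta^{-2}e^{-c\tau\delta}.
\]
Every point of $U_{t^*+\delta}$ is within $C\delta$ of a ball of radius $c\delta$ contained in $U_{t^*-2\delta}$. Comparing $w\in C^{2,\alpha}$ with its Taylor polynomial on that ball yields
\[
 |D^2w|\le C\delta^\alpha+C\delta^{-4-n/2}e^{-c\tau\delta}<\tau^{-\beta}\qquad\text{on }U_{t^*+\delta}
\]
for large $\tau$. It follows that $t^*=2r$. Letting $\tau\to\infty$ gives $D^2w=0$, and hence $w=0$, on $\{|y|<2r\}$.

\subsection{Lipschitz right-hand sides}\label{sec:lip}

Now let $F$ be arbitrary and $f$ Lipschitz. Near $x_0$,
\[
 \bar a:D^2w=0,\qquad\bar a=\int_0^1DF(D^2v+\sigma D^2w)\,d\sigma ,
\]
and $\bar a$ is log-Lipschitz by Lemma~\ref{lem:reg}. Continuation for such coefficients goes back to \cite{Tarama}. We include a short proof of \eqref{eq:double} with $y=x$.

We claim that there is $\theta\in(0,1)$ such that, for large $N$ and $s=1/\log N$,
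\begin{equation}\label{eq:step}
 |w|\le e^{-N}\text{ on }B_s(x)\quad\Longrightarrow\quad|w|\le e^{-\theta N}\text{ on }B_{2s}(x).
\end{equation}
Mollify $\bar a$ at scale $1/N$ and rescale $B_s(x)$ to $B_1$. The resulting matrix $G$ has a Lipschitz constant independent of $N$, and it differs from the rescaled $\bar a$ by $O(N^{-1}\log N)$. So the rescaled function $W$ satisfies \eqref{eq:hyp} with $\tau=\sigma N$, for any fixed $\sigma>0$ and large $N$. Interpolation with the $C^2$ bound gives $|DW|\le Ce^{-N/2}$ on $B_{3/4}$. Use \eqref{eq:cut} on the annulus $1/2<|y|<4$, with a cutoff equal to $1$ for $3/4\le|y|\le3$. This gives
\[
 \|W\|_{L^2(1<|y|<5/2)}\le C\bigl(e^{C\sigma N-N/2}+e^{-c\sigma N}\bigr).
\]
Choosing $\sigma$ small and using the Lipschitz bound for $W$ proves \eqref{eq:step}.

Let $w=0$ on $B_r$. Fix a large $N_0$ and put $N_j=\theta^{-j}N_0$. By \eqref{eq:step}, a bound $|w|\le e^{-N_j}$ on $B_R$, with $r\le R\le2r$, gives $|w|\le e^{-N_{j-1}}$ on $B_{R+1/\log N_j}$. Since $\sum_j1/\log N_j=\infty$, starting from a large $j$ yields $|w|\le e^{-N_0}$ on $B_{2r}$. As $N_0$ is arbitrarily large, \eqref{eq:double} follows.

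\section{Approximate solutions in three variables}\label{sec:waves}

We turn to Theorem~\ref{thm:counter}. Normalize $F$ at $M_0$, let $\B=D^2F(0)$, and choose the vectors of Lemma~\ref{lem:frame}. All functions will depend only on $X=(t,x)\in\R\times\R^2$, where $t$ is the coordinate along $\nu$ and $x$ lies in $\operatorname{span}(e,e')$. We seek
\[
 v=\phi(t)+\psi,\qquad u=v+w_0+z,
\]
where $\phi,w_0$ are explicit and $\psi,z$ are corrections.

In case (A), fix $2<p<1/\alpha$ and $q=p-1$. In case (B), fix $1<q<1/\alpha$ and $p>(q+1)/(1-\alpha)$. Set
\[
 k_j=j^p,\qquad T_j=j^{-q},\qquad t_j=-\sum_{i\ge j}T_i,\qquad I_j=[t_j,t_{j+1}).
\]
Then $t_j\uparrow0$ and $k_jT_j\ge j$. Only large $j$ will be used, and $o(1)$ refers to $j\to\infty$. On $I_j$ put $k(t)=k_j$ and $\rho(t)=k_j^{-\alpha}$. Extend $\omega_1,\omega_2$ periodically by $\omega_{j+2}=\omega_j$.

For small $s$, let $\lambda_j(s)$ be the root near $1$ of
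\[
 DF(s\nu^2):(-\lambda\nu+i\omega_j)^2=0 .
\]
Then $\lambda_j(0)=1$ and $\re\lambda_j'(0)=\frac12\B[\nu^2,\omega_j^2-\nu^2]$. Thus
\[
 \re\bigl(\lambda_j(s)-\lambda_{j+1}(s)\bigr)=\gamma_js+O(s^2),\qquad\gamma_{j+1}=-\gamma_j,
\]
and $\gamma_j\ne0$ in case (B) by \eqref{eq:aniso}.

In case (A) take $s(t)\equiv0$ and $K=0$. In case (B) take $K=3p$ and
\[
 s(t)=\frac{K}{j\gamma_j}\,h\Bigl(\frac{t-t_j}{T_j}\Bigr)\quad\text{on }I_j,\qquad s=0\quad\text{for }t\ge0 .
\]
Here $h\in C_c^\infty(0,1)$, $0\le h\le1$, and $h=1$ on $[1/8,7/8]$. Since $q\alpha<1$, we have $s\in C^\alpha$. Let $\phi''=s$, with $\phi=0$ for $t\ge0$.

Let $E_j(t)$ be nonzero solutions of $E_j'=-k_j\lambda_j(s(t))E_j$, scaled so that $|E_j|=|E_{j+1}|$ at the midpoint of $I_j$. Let $\chi_j(t)$ rise smoothly from $0$ to $1$ in the first quarter of $I_{j-1}$ and fall back to $0$ in the last quarter of $I_j$, with $|\chi_j^{(m)}|\le C_mT_j^{-m}$. Define
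\[
 w_0=\re\sum_j\chi_jE_j\,e^{ik_j\omega_j\cdot x},\qquad A(t)=\sum_j\chi_j|E_j| .
\]
Locally $w_0$ will be compared with the harmonic functions
\[
 W_c(X)=e^{-t}\re\bigl(c_1e^{i\omega_1\cdot x}+c_2e^{i\omega_2\cdot x}\bigr),\qquad c\in\mathbb C^2,\quad|c_1|+|c_2|=1 .
\]
For $X=(t,x)$ with $t<0$, we measure functions at the scale $1/k(t)$ by
\[
 |g|_{m,X}=\bigl\|g\bigl(X+\cdot/k(t)\bigr)\bigr\|_{C^{m,\alpha}(B_1)} .
\]

\begin{lemma}\label{lem:waves}
The following hold as $t\uparrow0$, uniformly in $x$.
\begin{enumerate}
\item $A'/A=-(1+o(1))k$. In particular, $Ak^m\to0$ for every $m$.
\item There is $c=c(X)$ such that $A(t)^{-1}w_0(X+\cdot/k(t))-W_c\to0$ in $C^3(B_R)$ for every fixed $R$.
\item $\bigl|F(D^2\phi+D^2w_0)-F(D^2\phi)\bigr|_{0,X}=o(\rho k^2A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $I_j$,
\[
 \frac d{dt}\log\frac{|E_{j+1}|}{|E_j|}=\frac{k_j}j\bigl(Kh-p+o(1)\bigr).
\]
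In case (A), $k_jT_j/j=1$, so $|E_j|$ and $|E_{j+1}|$ are comparable on $I_j$. In case (B), integrate from the midpoint. The logarithm of the ratio is at most $-\frac p4j^{p-q-1}$ on the first quarter of $I_j$, and at least $\frac p4j^{p-q-1}$ on the last quarter. So in both cases $|E_j|\le CA$ on $I_{j-1}\cup I_j$. In case (B), $|E_j|/A$ is moreover smaller than any power of $1/j$ on $\supp\chi_j'$.

At the scale $1/k$, the derivatives of $\chi_j$ are $O(1/(k_jT_j))=o(1)$. Also $\lambda_j(s)\to1$ and $k_{j+1}/k_j\to1$. This proves the formula in (1), and it proves (2) with $c$ given by the two numbers $\chi_jE_je^{ik_j\omega_j\cdot x}/A$ at $X$. Since $k_jT_j\ge j$, $\log A$ drops by at least $j/2$ across $I_j$. This completes (1).

For (3), the Taylor remainder beyond $DF(s\nu^2):D^2w_0$ is $O(k^4A^2)=o(\rho k^2A)$. By the choice of $\lambda_j$, the linear term consists only of terms containing $s'$ or a derivative of some $\chi_j$. We measure them relative to $k^2A$. In case (A) only the cutoff terms occur, and they are $O(1/j)=O(k^{-1/p})=o(\rho)$. In case (B) the cutoff terms are negligible, and the others are $O(j^{q-1-p})=o(\rho)$. The same bounds hold after one rescaled derivative.
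\end{proof}

\section{Inverting the frozen operator}\label{sec:inverse}

Linearizing the equation for the pair at $W_c$ leads to
\[
 L_c(\psi,z)=e^t\bigl(\Delta(e^{-t}z)+\B[D^2W_c,D^2\psi]\bigr).
\]
The spaces below consist of bounded functions on $\R^3$.

\begin{lemma}\label{lem:inverse}
The operator $L_c:C^{2,\alpha}\times C^{2,\alpha}\to C^\alpha$ has a linear right inverse $R_c$ that preserves real functions and is bounded uniformly in $c$.
\end{lemma}

\begin{proof}
Fix $c$. By symmetry we may assume $c_1\ne0$.

\textbf{Step 1: The two parts of $L_c$.} On $z$, the operator acts as the Fourier multiplier $(i\sigma-1)^2-|\xi|^2$, where $(\sigma,\xi)$ is dual to $(t,x)$. This symbol is elliptic at infinity and vanishes exactly on the circle $\mathcal C=\{\sigma=0,\ |\xi|=1\}$.

On $\psi$, it acts as a sum of four multipliers, each followed by a shift. Put $b_l(\eta)=\B[\zeta_l^2,\eta^2]$. The frequency $\eta$ is sent to $\eta+\omega_l$ with factor $-\frac12c_lb_l(\eta)$, and to $\eta-\omega_l$ with the conjugate factor.

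Call a frequency \emph{good} if it has a neighborhood $V$ such that $L_c(\psi,z)=r$ can be solved, by a bounded linear operator, for all $r\in C^\alpha$ with spectrum in $V$. Every frequency outside $\mathcal C$ is good, using $z$ alone.

Suppose that $b_1(\eta)\ne0$, that $m$ is one of $\eta\pm\omega_1$, and that the other three points among $\eta\pm\omega_1,\eta\pm\omega_2$ are good. Then $m$ is good. Indeed, for $r$ with spectrum near $m$, shift $r$ to $\eta$ and divide by the nonzero factor to define $\psi$. Then $L_c(\psi,0)-r$ is a sum of three functions with spectra near the other three points, and these can be removed. Only smooth compactly supported multipliers are used, so all the operators are bounded.

\textbf{Step 2: Every point of $\mathcal C$ is good.} For $m=\pm\omega_1$, take $\eta=2m$. Then $b_1(\eta)\ne0$ by \eqref{eq:H}. The other three points are $3m$ and $2m\pm\omega_2$, which lie outside $\mathcal C$.

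For any other $m\in\mathcal C$, the vectors $\eta_\pm=m\pm\omega_1$ are nonzero and orthogonal. Therefore
\[
 \frac{b_1(\eta_+)}{|\eta_+|^2}+\frac{b_1(\eta_-)}{|\eta_-|^2}=\B[\zeta_1^2,e^2+e'^2]\ne0 .
\]
Choose $\eta=m+\epsilon\omega_1$, $\epsilon=\pm1$, with $b_1(\eta)\ne0$. The point $m+2\epsilon\omega_1$ is not on $\mathcal C$. If $\eta\pm\omega_2\in\mathcal C$, then $\eta$ lies on the unit circles centered at $\epsilon\omega_1$ and at $\mp\omega_2$. These circles meet only at $0$ and at $\epsilon\omega_1\mp\omega_2$. Since $\eta\ne0$, we get $\eta\pm\omega_2=\epsilon\omega_1$, which is already known to be good. Thus $m$ is good.

\textbf{Step 3: Assemble the inverse.} Split $r$ by a finite smooth partition of unity in frequency near $\mathcal C$, and apply Step~2 to each piece. Solve for the remainder with $z$. Its multiplier is a symbol of order $-2$, so it maps $C^\alpha$ to $C^{2,\alpha}$. Since $L_c$ has real coefficients, taking real parts gives a real right inverse $R_c$.

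Finally, $\|L_{c'}-L_c\|\le C|c'-c|$. For $c'$ near $c$, the operator $R_c(L_{c'}R_c)^{-1}$ is therefore a right inverse of $L_{c'}$ with norm at most $2\|R_c\|$. Compactness of the set of $c$ gives a uniform bound.
\end{proof}

\section{Patching and the exact equation}\label{sec:exact}

Let $J$ be large. In this section suprema are taken over $t_{J-2}\le t<0$ and $x\in\R^2$, and $o(1)$ refers to $J\to\infty$. Define
\[
 \|r\|_{\mathcal Y}=\sup_X\frac{|r|_{0,X}}{\rho k^2A},\qquad
 \|(\psi,z)\|_{\mathcal X}=\sup_X\frac1\rho\Bigl(k^2|\psi|_{2,X}+\frac{|z|_{2,X}}A\Bigr),
\]
and
\[
 \mathcal L(\psi,z)=\Delta z+\B[D^2w_0,D^2\psi].
\]
Let $\mathcal Y_J$ be the Banach space of real functions $r$ with $\|r\|_{\mathcal Y}<\infty$ that vanish for $t\le t_J$.

\begin{lemma}\label{lem:patch}
For every $N\ge1$ and all $J$ large depending on $N$, there is a linear map $\mathcal S$ on $\mathcal Y_J$ with
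\[
 \|\mathcal Sr\|_{\mathcal X}\le C\|r\|_{\mathcal Y},\qquad
 \|\mathcal L\mathcal Sr-r\|_{\mathcal Y}\le\bigl(C/N+o(1)\bigr)\|r\|_{\mathcal Y}.
\]
The constant $C$ is independent of $N$ and $J$.
\end{lemma}

\begin{proof}
Since $k_jT_j\to\infty$, the function $k$ changes by a factor $1+o(1)$ over distances $O(N/k)$. So we can cover $\{t_J\le t<0\}$ by balls $B^l$, with centers $X_l$ and radii $N/\hat k_l$, whose doubles lie in $\{t_{J-1}<t<0\}$ and have overlap bounded by an absolute constant. Here $\hat k_l,\hat\rho_l,\hat A_l$ denote the values of $k,\rho,A$ at $X_l$. Choose $\vartheta_l\in C_c^\infty(B^l)$ summing to $1$ on $\{t_J\le t<0\}$, and $\tilde\vartheta_l\in C_c^\infty(2B^l)$ equal to $1$ on $B^l$. Their derivatives of order $m\le3$ may be taken at most $C(\hat k_l/N)^m$.

Write $Y=\hat k_l(X-X_l)$, with first coordinate $Y^0$. By Lemma~\ref{lem:waves}(1), $A=(1+o(1))\hat A_le^{-Y^0}$ on $2B^l$. Hence
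\[
 r_l(Y)=\frac{e^{Y^0}(\vartheta_lr)(X)}{\hat\rho_l\hat k_l^2\hat A_l}
 \qquad\text{satisfies}\qquad\|r_l\|_{C^\alpha}\le C\|r\|_{\mathcal Y}.
\]
Let $(\psi_l,z_l)=R_{c(X_l)}r_l$ and
\[
 \mathcal Sr=\sum_l\hat\rho_l\,\tilde\vartheta_l(X)\Bigl(\hat k_l^{-2}\psi_l(Y),\ \hat A_le^{-Y^0}z_l(Y)\Bigr).
\]
Lemma~\ref{lem:inverse} and the bounded overlap give the first estimate.

Apply $\mathcal L$ to the $l$-th term. If $w_0$ is replaced by the rescaled $W_{c(X_l)}$ and no derivative falls on $\tilde\vartheta_l$, the result is exactly $\vartheta_lr$. By Lemma~\ref{lem:waves}(2), the replacement costs $o(1)\|r\|_{\mathcal Y}$. The terms containing derivatives of $\tilde\vartheta_l$ cost $CN^{-1}\|r\|_{\mathcal Y}$. Summing with bounded overlap proves the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Put $M=D^2\phi+D^2\psi$ and $w=w_0+z$. We must find a zero of
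\[
 \mathcal N(\psi,z)=F(M+D^2w)-F(M).
\]
Its differential is
\[
 D\mathcal N(\psi,z)(\dot\psi,\dot z)=DF(M+D^2w):D^2\dot z+\int_0^1D^2F(M+\sigma D^2w)[D^2w,D^2\dot\psi]\,d\sigma .
\]
On a fixed bounded subset of $\mathcal X$ we have
\[
 |M|_{0,X}+|D^2w|_{0,X}=o(1),\qquad|D^2w_0|_{0,X}\le Ck^2A,\qquad|D^2z|_{0,X}\le C\rho k^2A .
\]
Since $C^\alpha(B_1)$ is an algebra and $F$ is smooth, it follows that $\|D\mathcal N-\mathcal L\|_{\mathcal X\to\mathcal Y}=o(1)$ on that set. Also $\|\mathcal N(0,0)\|_{\mathcal Y}=o(1)$ by Lemma~\ref{lem:waves}(3).

Let $\chi(t)$ rise from $0$ to $1$ across $I_J$, with $|\chi'|\le C/T_J$. Define
\[
 \mathcal Tr=\chi\,\bigl(r-\mathcal N(\mathcal Sr)\bigr),\qquad r\in\mathcal Y_J .
\]
Then $\|\mathcal T0\|_{\mathcal Y}=o(1)$. By Lemma~\ref{lem:patch}, $\mathcal T$ has Lipschitz constant $C/N+o(1)$ on the unit ball of $\mathcal Y_J$. Choose first $N$ and then $J$ large. Then $\mathcal T$ is a contraction of that ball into itself. If $r$ is its fixed point, $(\psi,z)=\mathcal Sr$ satisfies $\mathcal N(\psi,z)=0$ for $t_{J+1}<t<0$.

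Extend $\psi$ and $w$ by zero to $t\ge0$. Both tend to zero uniformly as $t\uparrow0$, together with their first two derivatives. For $g=D^2\psi$ or $g=D^2w$ we have $|g|_{0,X}\le Ck(t)^{-\alpha}$. Take $X=(t,x)$ and $X'=(t',x')$ with $t<0$ and $t\le t'$. If $|X-X'|<1/k(t)$, this bound directly gives $|g(X)-g(X')|\le C|X-X'|^\alpha$. Otherwise, since $k$ is nondecreasing,
\[
 |g(X)|+|g(X')|\le Ck(t)^{-\alpha}\le C|X-X'|^\alpha .
\]
Thus $v=\phi+\psi$ and $u=v+w$ belong to $C^{2,\alpha}(\{t>t_{J+1}\})$. They vanish for $t\ge0$ and satisfy $F(D^2u)=F(D^2v)$.

By Lemma~\ref{lem:waves}(2), $\sup|w_0|\ge cA$ on every ball of radius $1/k$ close to $\{t=0\}$, while $|z|\le C\rho A$. So $u\not\equiv v$ in every neighborhood of the origin. Replacing $u,v$ by $\delta^{-2}u(\delta X)$, $\delta^{-2}v(\delta X)$ makes the $C^\alpha$ norms of the Hessians $O(\delta^\alpha)$ on any fixed ball. Undoing the normalization completes the proof.
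\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:examples}}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $F$ is flat throughout $\Gamma$, then $\partial_Xa=\mu(a:X)a$. So $a$ is everywhere a positive multiple of one constant matrix $a_0$. Near a point $x_0$ as in Section~\ref{sec:uc}, this gives $a_0:D^2w=0$. Thus $w$ is analytic there, and (1) follows.

The positive statements in (2) and (3) were proved in Sections~\ref{sec:half} and~\ref{sec:lip}. The negative statements are cases (A) and (B) of Theorem~\ref{thm:counter}, since $f=F(D^2v)$ is $C^\alpha$ when $v\in C^{2,\alpha}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For $F=\log\det(u_{j\bar k})$ at $M=I$, the matrix $a$ is a multiple of $I$, and $\B[\xi^2,\eta^2]$ is a nonzero multiple of $|\sum_j\xi_j\bar\eta_j|^2$. For unit $\xi$, this expression equals $1$ when $\eta=i\xi$. It vanishes when $\eta$ is complex orthogonal to $\xi$, which is possible for $m\ge2$. So $F$ is not isotropic.

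For $F=\sigma_k$ on its G\aa rding cone, take $M=\operatorname{diag}(s,1,\dots,1)$ with $s>0$. Isotropy at $M$ requires $a_{22}\B[e_1^2,e_2^2]=a_{11}\B[e_2^2,e_3^2]$, that is,
\[
 \binom{n-2}{k-2}\left[\binom{n-2}{k-1}+s\binom{n-2}{k-2}\right]
 =\binom{n-1}{k-1}\left[\binom{n-3}{k-2}+s\binom{n-3}{k-3}\right].
\]
The ratio of the coefficients of $s$ on the right and on the left is
\[
 \frac{(n-1)(k-2)}{(k-1)(n-2)},
\]
which equals $1$ only for $k=n$. So $\sigma_k$ is not isotropic when $2\le k<n$.

For $\tr\arctan M$, $-\tr M^{-1}$ and $\log\det M$, differentiation gives $\B[\xi^2,\eta^2]=a(\xi,\eta)\,b(\xi,\eta)$ with
\[
 b=-2M(I+M^2)^{-1},\qquad b=-2M^{-1},\qquad b=-M^{-1},
\]
respectively. By Lemma~\ref{lem:iso}, these operators are isotropic and not flat. On positive matrices, $\sigma_n/\sigma_{n-1}$ and $\det$ are increasing functions of the last two. Theorem~\ref{thm:main} now gives all the assertions.
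\end{proof}

\end{document}
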